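\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\Ht}{\widetilde H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\msum}{\sideset{}{'}\sum}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
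\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Schur positivity of $\Delta_{s_\nu}e_n$ and $\Delta'_{s_\nu}e_n$ for every partition $\nu$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that $\Delta_{s_\nu}e_n$ is Schur positive for every $n$ and every partition $\nu$, as conjectured by Bergeron, Garsia, Haiman, and Tesler~\cite{BGHT99}. We also prove the stronger conjecture that $\Delta'_{s_\nu}e_n$ is Schur positive, and we identify its Schur coefficients as multiplicities in a graded representation of $S_n\times S_{|\nu|}$. The proof carries the lowers and uppers of Hawkes~\cite{Hawkes26} from Dyck sequences to vector bundles on the projective line. Its two main external tools are Mellit's count of nilpotent endomorphisms~\cite{Mellit20} and Springer theory.
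\end{abstract}

\section*{Introduction}

For a partition $\mu$, let $\Ht_\mu$ be the modified Macdonald polynomial and put $B_\mu=\sum_{(i,j)\in\mu}q^{j-1}t^{i-1}$. A symmetric function $f$ gives two linear operators, defined by $\Delta_f\Ht_\mu=f[B_\mu]\Ht_\mu$ and $\Delta'_f\Ht_\mu=f[B_\mu-1]\Ht_\mu$. We prove that
\begin{equation}\label{eq:unprimed}
 \langle\Delta_{s_\nu}e_n,s_\lambda\rangle\in\N[q,t]
\end{equation}
for all partitions $\nu$ and $\lambda\vdash n$, and more strongly that
\begin{equation}\label{eq:primed}
 \langle\Delta'_{s_\nu}e_n,s_\lambda\rangle\in\N[q,t].
\end{equation}
Statement~\eqref{eq:unprimed} was conjectured in the 1999 paper that introduced the Delta operators~\cite{BGHT99}; see also \cite[Section~3]{Haiman02}. Statement~\eqref{eq:primed} was suggested by computations of Haglund and Wilson; see~\cite{HRS19}.

In Section~1 we attach lowers and uppers to a vector bundle with a nilpotent endomorphism. They cancel across consecutive areas and leave $\Delta'_{e_\gamma}e_n$ as a signed count of skeletons. In Section~2 we reduce this to an unsigned count in which $e_\gamma$ may be replaced by any symmetric function (Theorem~\ref{thm:formula}). In Section~3 we show that the spaces being counted have no odd cohomology. In Section~4 we let $S_n\times S_{|\nu|}$ act on their cohomology and obtain \eqref{eq:primed} and \eqref{eq:unprimed} in Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

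Haiman~\cite{Haiman02} proved that $\Delta_{s_\nu}\nabla e_n$ is Schur positive, which is \eqref{eq:unprimed} when $\nu$ has exactly $n$ parts. The case of one column follows from the rise version of the Delta conjecture~\cite{HRW18}, proved in~\cite{DM22,BHMPS23}, and \cite{BHMPS23} also gives \eqref{eq:unprimed} for one row. Haglund, Rhoades, and Shimozono~\cite{HRS19} treated all $\nu$ at $t=0$. Recent work has settled the valley version of the Delta conjecture~\cite{BGLQZ26} and conjectures of~\cite{BGHT99} about $\nabla$~\cite{BHMPS21,QZ26,GKQZ26}. We know of no earlier proof of \eqref{eq:unprimed} or \eqref{eq:primed} for general $\nu$.

Our starting point is the method by which Hawkes~\cite{Hawkes26} compares Dyck paths of consecutive areas. He encodes them twice, as lowers and as uppers together with skeletons, and then balances lowers against uppers one key at a time. We use the same scheme, with an elementary modification of a bundle in place of the extraction of an entry. The use of~\cite{Mellit20} to compute Macdonald operators is due to Carlsson and Mellit~\cite{CM20}, who treat powers of $\nabla$ and also cancel terms by a rotation. Trading nilpotent endomorphisms for the Serre dual maps is an idea of Mozgovoy and Schiffmann~\cite{MS20}, and Springer theory was applied to the shuffle formula by Hikita~\cite{Hikita14}.

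\section{Lowers and uppers}

The case $n=1$ is trivial, so fix $n\ge2$ and $m\ge0$. In Sections~1 and~2, $q\ge m+2$ is a prime power, all objects are defined over $\F_q$, and our identities are identities of power series in $t$. A primed sum runs over isomorphism classes, each weighted by the reciprocal of its number of automorphisms.

\subsection{Definitions}

Let $\Pi_\mu$ be the product of $1-q^{j-1}t^{i-1}$ over the cells $(i,j)\ne(1,1)$ of $\mu$. Let $w_\mu$ be the product of $(q^{a}-t^{l+1})(t^{l}-q^{a+1})$ over all cells, where $a$ and $l$ are the arm and leg of the cell. We use two standard identities~\cite[Chapter~2]{Haglund08}:
\begin{equation}\label{eq:standard}
 \langle\Ht_\mu,e_kh_{n-k}\rangle=e_k[B_\mu],
 \qquad
 e_n=(1-q)(1-t)\sum_{\mu\vdash n}\frac{B_\mu\Pi_\mu\Ht_\mu}{w_\mu}.
\end{equation}
Write $[c]=1+q+\cdots+q^{c-1}$ and $(q;q)_c=(1-q)\cdots(1-q^c)$. For a composition $\alpha$, put $b(\alpha)=\sum_i\binom{\alpha_i}2$.

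\begin{definition}
A \emph{flag of type} $\alpha=(\alpha_1,\ldots,\alpha_N)$ in a vector space $V$ is a sequence $0=F_0\subseteq\cdots\subseteq F_N=V$ with $\dim F_i/F_{i-1}=\alpha_i$. For $A\in\End(V)$, let $\Fl(A)$ be the symmetric function of degree $\dim V$ such that $\langle\Fl(A),h_\alpha\rangle$ is the number of $A$-stable flags of type $\alpha$.
\end{definition}

Under the identification of the Hall algebra with symmetric functions~\cite[III.3]{Macdonald95}, the zero endomorphism of $\F_q^k$ corresponds to $q^{-\binom k2}e_k$. Thus, if $A$ is nilpotent and $c=\dim\ker A$, then
\begin{align}
 \langle\Fl(A),e_\alpha\rangle&=q^{b(\alpha)}\#\{F\text{ of type }\alpha: AF_i\subseteq F_{i-1}\text{ for all }i\},\label{eq:strict}\\
 \langle\Fl(A),e_kh_{\dim V-k}\rangle&=q^{\binom k2}\binom ck_{\!q}=e_k\bigl[[c]\bigr].\label{eq:hook}
\end{align}

Let $z$ be the coordinate on $\A^1=\PP^1\setminus\{\infty\}$. We write $E|_p$ for the fiber of a vector bundle $E$ at $p$, and $\xi_p$ for the value at $p$ of a map $\xi$ of bundles.

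\begin{definition}
A vector bundle $E\cong\bigoplus_{i=1}^n\cO(-a_i)$ on $\PP^1$ is \emph{nonpositive} if every $a_i\ge0$. Equivalently, $H^0(E(-1))=0$. Its \emph{area} is $\area(E)=\sum_ia_i$.
\end{definition}

A nonzero global section of a nonpositive bundle vanishes nowhere.

\begin{definition}
A \emph{key} is a pair $(E,\xi)$, where $E$ is a nonpositive bundle of rank $n$ and $\xi$ is a nilpotent endomorphism of $E$. For a point $p$, put $c_p=\dim\ker\xi_p$.
\end{definition}

The following is the genus zero case of Mellit's count of parabolic bundles with a nilpotent endomorphism~\cite{Mellit20}; see also~\cite{CM20}.

\begin{theorem}[Mellit]\label{thm:mellit}
Let $\Sigma$ be a set of rational points of $\PP^1$, with an alphabet $X_p$ for each $p\in\Sigma$. Then, summing over keys,
\[
 \msum_{(E,\xi)}t^{\area(E)}\prod_{p\in\Sigma}\Fl(\xi_p)[X_p]
 =(-1)^n\sum_{\mu\vdash n}\frac{\prod_{p\in\Sigma}\Ht_\mu[X_p]}{w_\mu}.
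\]
\end{theorem}

Fix a partition $\gamma=(\gamma_1,\ldots,\gamma_s)$ of $m$ and distinct points $p_1,\ldots,p_s\in\F_q\setminus\{0,1\}$.

\begin{definition}
The \emph{weight} of a key is
\[
 \wt(E,\xi)=\Fl(\xi_\infty)\,(q;q)_{c_1-1}\prod_{j=1}^s e_{\gamma_j}\bigl[[c_{p_j}]-1\bigr].
\]
\end{definition}

\begin{definition}
A \emph{lower} is a key together with a $\xi_0$-stable hyperplane $H\subset E|_0$. An \emph{upper} is a key together with a $\xi_0$-stable line $L\subset E|_0$. The area and weight of a lower or upper are those of its key.
\end{definition}

\begin{definition}
A \emph{skeleton} is an upper whose line is spanned by the value at $0$ of a global section of $E$.
\end{definition}

\subsection{Balance}

\begin{lemma}\label{lem:balance}
Every key supports exactly $[c_0]$ lowers and $[c_0]$ uppers. Moreover,
\[
 \Delta'_{e_\gamma}e_n=(-1)^n(1-q)(1-t)\msum_{(E,\xi)}t^{\area(E)}\,[c_0]\wt(E,\xi).
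\]
\end{lemma}

\begin{proof}
Since $\xi_0$ is nilpotent, a line is stable exactly when it lies in the kernel, and a hyperplane is stable exactly when it contains the image. This gives the first statement.

Apply Theorem~\ref{thm:mellit} with $\Sigma=\{\infty,0,1,p_1,\ldots,p_s\}$. By \eqref{eq:standard} and \eqref{eq:hook}, pairing with $e_kh_{n-k}$ in the alphabet $X_p$ turns the factor at $p$ into $e_k[[c_p]]$ on the left and into $e_k[B_\mu]$ on the right. Taking linear combinations, we may use any of the following corresponding factors:
\[
 [c_p]\leftrightarrow B_\mu,\qquad
 e_k\bigl[[c_p]-1\bigr]\leftrightarrow e_k[B_\mu-1],\qquad
 (q;q)_{c_p-1}\leftrightarrow\Pi_\mu.
\]
The third is the alternating sum of the second over $k$. Use the first at $0$, the second at each $p_j$, and the third at $1$, and compare with the expansion of $e_n$ in \eqref{eq:standard}.
\end{proof}

\subsection{Telescoping}

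\paragraph{The map $\phi$ from lowers to uppers.}
Given a lower $(E,\xi,H)$, let $E^-\subset E$ be the sheaf of sections whose value at $0$ lies in $H$. It is a $\xi$-stable nonpositive bundle. Let $L$ be the kernel of $E^-|_0\to E|_0$, and set $\phi(E,\xi,H)=(E^-,\xi,L)$.

\begin{lemma}\label{lem:phi}
The map $\phi$ is a bijection from isomorphism classes of lowers of area $a$ to isomorphism classes of uppers of area $a+1$ that are not skeletons. It preserves weights and automorphism groups.
\end{lemma}

\begin{proof}
Given an upper $(E,\xi,L)$, let $E^+\supset E$ be the sheaf of sections that may have a simple pole at $0$ with residue in $L$. Then $\xi$ extends to $E^+$, and the image $H$ of $E|_0\to E^+|_0$ is a stable hyperplane. The two constructions are functorial and undo each other, and neither changes anything away from $0$.

It remains to decide when $E^+$ is nonpositive. The sheaf $E^+(-1)$ is isomorphic to the sheaf of sections of $E$ whose value at $0$ lies in $L$. This has a nonzero global section exactly when the upper is a skeleton.
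\end{proof}

\begin{definition}
A \emph{pointed bundle} is a pair $(E,v)$, where $E$ is a nonpositive bundle of rank $n$ and $v$ is a nonzero global section. We write $\bar E=E/\cO v$.
\end{definition}

Up to isomorphism there is one pointed bundle for each sequence $0=a_1\le\cdots\le a_n$, with $v$ generating the first summand.

\begin{corollary}\label{cor:skeleton}
Summing over pointed bundles $(E,v)$ and over nilpotent $\xi\in\End(E)$ with $\xi v=0$,
\[
 \Delta'_{e_\gamma}e_n=(-1)^{n-1}\msum_{(E,v)}t^{\area(E)}\sum_{\xi}\wt(E,\xi).
\]
\end{corollary}

\begin{proof}
The sum in Lemma~\ref{lem:balance} is the generating function of the uppers and also that of the lowers. By Lemma~\ref{lem:phi}, its product with $1-t$ is the generating function of the skeletons. The line of a skeleton comes from exactly $q-1$ sections $v$. The line spanned by $v(0)$ is stable exactly when $\xi v$ vanishes at $0$, that is, when $\xi v=0$.
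\end{proof}

\section{Reduction}

Corollary~\ref{cor:skeleton} has two defects. It needs a separate point for each part of $\gamma$, and the factor $(q;q)_{c_1-1}$ changes sign. We remove these in turn. Fix a composition $\alpha=(\alpha_1,\ldots,\alpha_N)$ of $n$.

\subsection{Flagged bundles}

\begin{definition}
A \emph{flagged bundle} is a vector bundle $E$ on $\PP^1$ with a flag $0=F_0\subseteq\cdots\subseteq F_N=E|_\infty$, repetitions allowed. A map $(E,F)\to(E',F')$ is \emph{weak} if its value at $\infty$ sends each $F_i$ into $F'_i$, and \emph{strict} if it sends each $F_i$ into $F'_{i-1}$.
\end{definition}

\begin{definition}
For $w=Na+j$ with $1\le j\le N$, let $\cL_w$ be $\cO(-a)$ with the flag that jumps at $j$. We call $w$ its \emph{level} and $j$ its \emph{label}.
\end{definition}

\begin{lemma}\label{lem:split}
Every flagged bundle is a direct sum of bundles $\cL_w$. For a pointed bundle with a flag, $\cO v$ may be taken as one of the summands.
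\end{lemma}

\begin{proof}
Write the bundle as $\bigoplus\cO(-a_i)$ with $a_1\le a_2\le\cdots$, and with $\cO v$ first in the pointed case. Every upper unitriangular matrix is the value at $\infty$ of an automorphism fixing the first summand pointwise. By the Bruhat decomposition, one of these carries the flag to a coordinate flag.
\end{proof}

\begin{lemma}\label{lem:hom}
For $w=Na+j$ and $w'=Na'+j'$, put $\delta(w,w')=a-a'+1-\mathbf1_{\{j'>j\}}$.
\begin{enumerate}
\item If $w\ge w'$, the weak maps $\cL_w\to\cL_{w'}$ form a space of dimension $\delta(w,w')\ge1$, and every strict map $\cL_{w'}\to\cL_w$ is zero.
\item If $w<w'$, the strict maps $\cL_{w'}\to\cL_w$ form a space of dimension $1-\delta(w,w')\ge1$, and every weak map $\cL_w\to\cL_{w'}$ is zero.
\end{enumerate}
In each case the maps in the nonzero space have no common zero on $\A^1$.
\end{lemma}

\begin{proof}
A weak map is a section of $\cO(a-a')$ that must vanish at $\infty$ if $j'>j$. A strict map in the other direction is a section of $\cO(a'-a)$ that must vanish at $\infty$ unless $j'>j$. These are the polynomials in $z$ of degree at most $\delta-1$ and at most $-\delta$, respectively.
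\end{proof}

\subsection{Reduction to one point}

\begin{definition}
Let $(E,v)$ be a pointed bundle, and let $p_1,\ldots,p_s\in\F_q\setminus\{1\}$ be points that need not be distinct. A \emph{chain} of type $\gamma$ at these points is a sequence of vector bundles
\[
 \bar E=G_0\subset G_1\subset\cdots\subset G_s=G
\]
inside the sheaf of rational sections of $\bar E$, such that $G_j/G_{j-1}$ has length $\gamma_j$, is supported at $p_j$, and is killed by $z-p_j$.
\end{definition}

Write $\iota:E\to G$ for the natural map. At $1$ and at $\infty$ it is surjective, with kernel spanned by the value of $v$. A flag $F$ in $E|_\infty$ gives every $G_j$ the flag $\iota_\infty F$. Put
\[
 \sigma(F,G)=\sum_{\eta:G\to E\text{ strict}}(q;q)_{\dim\ker\eta_1}.
\]

\begin{lemma}\label{lem:onepoint}
Summing over flags $F$ of type $\alpha$ in $E|_\infty$ and chains of type $\gamma$ at $(0,\ldots,0)$,
\[
 \langle\Delta'_{e_\gamma}e_n,e_\alpha\rangle
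 =(-1)^{n-1}q^{m+b(\alpha)+b(\gamma)}\msum_{(E,v)}t^{\area(E)}\sum_F\sum_{G_\bullet}\sigma(F,G).
\]
\end{lemma}

\begin{proof}
We first prove the formula for chains at the distinct points of Section~1. An endomorphism $\xi$ with $\xi v=0$ is the same as a map $\bar\xi:\bar E\to E$, and $\dim\ker\bar\xi_p=c_p-1$. A chain at distinct points is determined by the subspaces $K_j=\ker(\bar E|_{p_j}\to G|_{p_j})$, which are arbitrary of dimension $\gamma_j$. The map $\bar\xi$ extends to $\eta:G\to E$, necessarily uniquely, exactly when $\bar\xi_{p_j}K_j=0$ for all $j$. Since
\[
 e_k\bigl[[c]-1\bigr]=q^{k+\binom k2}\binom{c-1}k_{\!q},
\]
the product over $j$ in $\wt(E,\xi)$ is $q^{m+b(\gamma)}$ times the number of chains to which $\bar\xi$ extends. By \eqref{eq:strict}, $\langle\Fl(\xi_\infty),e_\alpha\rangle$ is $q^{b(\alpha)}$ times the number of flags for which $\eta$ is strict. Conversely, if $\eta$ is strict then $\xi=\eta\iota$ is nilpotent, because it is nilpotent at $\infty$ and its characteristic polynomial is constant on $\PP^1$. The formula for distinct points now follows from Corollary~\ref{cor:skeleton}.

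For fixed $(E,v,F)$, the number $\sigma(F,G)$ depends only on the isomorphism class of the flagged bundle $G$. By Lemma~\ref{lem:split}, pulling back along a translation of $\A^1$ preserves the class of every flagged bundle. Hence the number of choices of $G_j$ in a given class depends on $\gamma_j$ and on the class of $G_{j-1}$, but not on $p_j$. We may therefore move every $p_j$ to $0$.
\end{proof}

\subsection{Pencils}

\begin{definition}
Fix a surjective linear map $\iota:V\to\bar V$. A map $\theta:V\to\bar V$ is \emph{cyclic} if $x\iota-\theta$ is surjective for every $x$ in the algebraic closure of the ground field.
\end{definition}

This is the rank test for a cyclic vector familiar from control theory~\cite{Hautus69}. We will use that, for cyclic $\theta$ and a subspace $W\subseteq V$,
\begin{equation}\label{eq:generate}
 \ker\iota\subseteq W\ \text{ and }\ \theta W\subseteq\iota W\quad\Longrightarrow\quad W=V.
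\end{equation}
Indeed, $\iota$ identifies $V/W$ with $\bar V/\iota W$, and the endomorphism induced by $\theta$ on this space has no eigenvalue.

For integers $r_1\le\cdots\le r_{n-1}\le n$, let $P(r)$ be the space of $(n-1)\times n$ matrices whose $i$th row is supported in the first $r_i$ positions. Let $P(r)^\perp$ be the space of $n\times(n-1)$ matrices whose $i$th column is supported in the last $n-r_i$ positions. Fix $\iota\in P(r)$ of rank $n-1$, so that $r_i\ge i$. We say that the first $i$ rows of $\theta\in P(r)$ are cyclic if they are cyclic with respect to the first $i$ rows of $\iota$.

Below, cohomology has coefficients in $\Ql$ and is taken over the algebraic closure. The next proof stratifies polynomials by their common factor, as in~\cite{Segal79}.

\begin{lemma}\label{lem:row}
Fix $i-1$ cyclic rows. Let $Z\subseteq\A^{r_i}$ be the set of $i$th rows for which the first $i$ rows are not cyclic. Let $\widetilde Z\subseteq Z\times\A^1$ be the set of pairs consisting of such a row and a value $x$ at which the first $i$ rows of $x\iota-\theta$ are dependent. Then $\widetilde Z$ is an affine bundle of rank $i-1$ over $\A^1$. The map $\widetilde Z\to Z$ is finite and surjective, and it induces an isomorphism on $H_c^*$. In particular $\#Z(\F_q)=q^i$.
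\end{lemma}

\begin{proof}
Write $\iota^{(i)}$ and $\theta^{(i)}$ for the $i$th rows. For fixed $x$, the condition is that $x\iota^{(i)}-\theta^{(i)}$ lie in the span of $i-1$ independent vectors of $\A^{r_i}$. This gives the first statement. The rows of $\iota$ are independent, so $\widetilde Z$ is closed in $\A^{r_i}\times\PP^1$. Hence it is finite over $\A^{r_i}$.

On the projective line with coordinate $x$, the fixed rows of $x\iota-\theta$ span a subbundle $\cO(-1)^{i-1}\subseteq\cO^{r_i}$. Let $K$ be the quotient, so that $H^0(K)=\A^{r_i}$. The row $x\iota^{(i)}-\theta^{(i)}$ gives a section of $K(1)$ whose value $u\ne0$ at $\infty$ is independent of $\theta^{(i)}$. This identifies the possible rows $\theta^{(i)}$ with all sections of $K(1)$ having the value $u$ at $\infty$, and it identifies $Z$ with those that have a zero.

Let $Z_d$ be the locus where there are exactly $d\ge1$ zeros, counted with multiplicity, and let $\widetilde Z_d$ be its preimage. Let $C_d$ be the variety of nowhere vanishing sections of $K(1-d)$ with value $u$ at $\infty$. A section in $Z_d$ is uniquely a monic polynomial of degree $d$ times an element of $C_d$. So multiplication gives finite bijections
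\[
 \A^d\times C_d\longrightarrow Z_d,\qquad
 \A^1\times\A^{d-1}\times C_d\longrightarrow\widetilde Z_d,
\]
and these do not change \'etale cohomology. Under them, $\widetilde Z_d\to Z_d$ becomes multiplication of monic polynomials $\A^1\times\A^{d-1}\to\A^d$. This is a finite surjection of affine spaces, so it is an isomorphism on $H_c^*$. The long exact sequences of the stratification give $H_c^*(Z)\cong H_c^*(\widetilde Z)$, and the trace formula gives the count.
\end{proof}

The second identity below is a rank count on a Ferrers board, of the kind studied in~\cite{Haglund98}.

\begin{lemma}\label{lem:products}
Put $\rho=\prod_{i=1}^{n-1}(1-q^{i-r_i})$. Then
\[
 \#\{\theta\in P(r):\theta\text{ cyclic}\}=\rho\cdot\#P(r),
 \qquad
 \sum_{\eta\in P(r)^\perp}(q;q)_{\dim\ker\eta}=(-1)^{n-1}q^{\binom n2}\rho.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:row}, the $i$th row of a cyclic $\theta$ can be chosen in $q^{r_i}-q^i$ ways once the earlier rows are fixed. This gives the first identity.

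For the second, choose the columns of $\eta$ in the order $i=n-1,\ldots,1$. Suppose the $n-1-i$ columns chosen before column $i$ have a kernel of dimension $c$. Their span lies in the space allowed for column $i$. Of the $q^{n-r_i}$ choices, the $q^{n-1-i-c}$ in this span multiply $(q;q)_c$ by $1-q^{c+1}$, and the others leave it unchanged. So column $i$ contributes the factor
\[
 q^{n-r_i}-q^{n-1-i-c}q^{c+1}=-q^{n-i}(1-q^{i-r_i}),
\]
whatever the value of $c$.
\end{proof}

\subsection{Reduction to cyclic triples}

\begin{definition}
A \emph{cyclic triple} on a pointed bundle $(E,v)$ is a triple $(G,\theta,A)$ such that
\begin{enumerate}
\item $G\supseteq\bar E$ is a vector bundle with $G/\bar E$ of length $m$ and supported at $0$;
\item $\theta:E\to G$ is a map whose value $\theta_1$ is cyclic with respect to $\iota_1$;
\item $A\in\End(E|_\infty)$ satisfies $\iota_\infty A=\theta_\infty$.
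\end{enumerate}
Write $Y_E$ for the set of cyclic triples, and $z_G$ for the nilpotent endomorphism of $G/\bar E$ given by multiplication by $z$.
\end{definition}

\begin{lemma}\label{lem:dual}
For a flag $F$ of type $\alpha$ and a bundle $G$ as in the definition,
\[
 \sigma(F,G)=(-1)^{n-1}q^{\area(E)-nm-n-b(\alpha)}\,
 \#\{(\theta,A):(G,\theta,A)\in Y_E,\ F\text{ is $A$-stable}\}.
\]
\end{lemma}

\begin{proof}
Split the flagged bundles $E$ and $G$, with levels $w_1\ge\cdots\ge w_n$ and $w'_1\ge\cdots\ge w'_{n-1}$, respectively. Put
\[
 r_i=\#\{k:w_k\ge w'_i\},\qquad D=\sum_{k,i}\delta(w_k,w'_i).
\]
By Lemma~\ref{lem:hom}, evaluation at $1$ maps the weak maps $E\to G$ onto $P(r)$ and the strict maps $G\to E$ onto $P(r)^\perp$. The space of weak maps has dimension $\sum\max(0,\delta)$, and the strict maps vanishing at $1$ form a space of dimension $\sum\max(0,-\delta)$. The first dimension exceeds the second by $D$. Since $\iota$ is weak, $\iota_1\in P(r)$. So Lemma~\ref{lem:products} gives
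\begin{equation}\label{eq:dual}
 \sigma(F,G)=(-1)^{n-1}q^{\binom n2-D}\,\#\{\theta\text{ weak}:\theta_1\text{ cyclic}\}.
\end{equation}

Let $v(\infty)\in F_j\setminus F_{j-1}$, and put $f=\dim F_{j-1}$. The labels of $G$ are those of $E$ with one $j$ removed. Hence the label of $w'_i$ exceeds that of $w_k$ for exactly $\binom n2-b(\alpha)-f$ pairs $(k,i)$. Also $\deg G=m-\area(E)$. Therefore
\[
\begin{aligned}
 D&=(n-1)\area(E)+n\bigl(m-\area(E)\bigr)+n(n-1)-\binom n2+b(\alpha)+f\\
 &=nm-\area(E)+\binom n2+b(\alpha)+f.
\end{aligned}
\]

Finally, there is an $A$ preserving $F$ with $\iota_\infty A=\theta_\infty$ exactly when $\theta$ is weak. Two choices differ by an arbitrary map from $E|_\infty/F_{j-1}$ to the line spanned by $v(\infty)$, so there are $q^{n-f}$ choices. On substituting into \eqref{eq:dual}, the two occurrences of $f$ cancel.
\end{proof}

Let $\omega$ be the involution with $\omega h_\alpha=e_\alpha$.

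\begin{theorem}\label{thm:formula}
For every symmetric function $g$ of degree $m$ with rational coefficients,
\[
 \omega\Delta'_ge_n=q^{-(n-1)m-n}\msum_{(E,v)}(qt)^{\area(E)}
 \sum_{(G,\theta,A)\in Y_E}\langle\Fl(z_G),g\rangle\,\Fl(A).
\]
Moreover, $Y_E$ is empty unless $a_{i+1}\le a_i+m$ for all $i$, so the sum is finite.
\end{theorem}

\begin{proof}
By linearity we may take $g=e_\gamma$ and pair both sides with $h_\alpha$. By \eqref{eq:strict}, $\langle\Fl(z_G),e_\gamma\rangle$ is $q^{b(\gamma)}$ times the number of chains of type $\gamma$ at $(0,\ldots,0)$ that end at $G$. The formula is then Lemma~\ref{lem:onepoint} combined with Lemma~\ref{lem:dual}.

For the last statement, note that $G\subseteq\bar E(m)$, where the twist allows poles at $0$. If $a_{i+1}>a_i+m$, then $\theta$ has no component from the first $i$ summands of $E$ to the last $n-i$ summands of $\bar E(m)$. The fiber at $1$ of the first $i$ summands then contradicts \eqref{eq:generate}.
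\end{proof}

\begin{example}
Take $n=2$ and $E=\cO\oplus\cO(-a)$ with $0\le a\le m$. Then $G=\cO(m-a)$ and $\Fl(z_G)=s_m$. A map $\theta$ is a pair of polynomials of degrees at most $m-a$ and $m$, and $\theta_1$ is cyclic when the first does not vanish at $1$. So $\#Y_E=(q-1)q^{2m-a+3}$, while $(E,v)$ has $(q-1)q^{a+1}$ automorphisms. If $a<m$, then $A$ is uniformly distributed and $\Fl(A)$ has mean $s_2+q^{-1}s_{11}$. If $a=m$, then $A$ is uniform among the matrices for which $v(\infty)$ is not an eigenvector, and the mean is $s_2$. Thus
\[
 \Delta'_{s_m}e_2=\sum_{a=0}^{m}q^{m-a}t^a\,s_{11}+\sum_{a=0}^{m-1}q^{m-1-a}t^a\,s_2,
\]
which is the known value of $\nabla^me_2$.
\end{example}

\section{Evenness}

From now on we fix a finite ground field $\F_{q_0}$ and regard $Y_E$ as a variety over it. It is locally closed in the product of a Grassmannian of $\bar E(m)/\bar E$ with $\Hom(E,\bar E(m))$ and $\End(E|_\infty)$. The group $\Gamma_E=\Aut(E,v)$ acts on it. This group is open in an affine space, so it is smooth and connected. For the cohomology of quotient stacks and the trace formula we refer to~\cite{LO08,Sun12}.

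\subsection{Definitions}

\begin{definition}
Let $\widetilde Y_E$ be the variety of cyclic triples together with an $A$-stable complete flag $F$ in $E|_\infty$ and a $z_G$-stable complete flag in $G/\bar E$. Put $\mathcal M_E=[\widetilde Y_E/\Gamma_E]$.
\end{definition}

The second flag is the same as a chain $G_\bullet$ of type $(1^m)$ at $(0,\ldots,0)$.

\begin{definition}
A stack over $\F_{q_0}$ is \emph{even} if its $H_c^*$ is finite-dimensional, vanishes in odd degrees, and has $q_0^i$ as the only eigenvalue of Frobenius in degree $2i$.
\end{definition}

By the long exact sequence, a stack is even if a closed substack and its complement are even. The total space of a fibration in affine spaces is even if and only if its base is, since their cohomology groups differ by a shift and a twist. Our goal is to show that $\mathcal M_E$ is even.

\subsection{Strata}\label{sec:strata}

We first fix the flag. By the proof of Lemma~\ref{lem:split}, each $\Gamma_E$-orbit of complete flags contains a coordinate flag $F$. So the orbits stratify $\mathcal M_E$ into finitely many stacks $[\widetilde Y_F/\Gamma_F]$, where $\widetilde Y_F$ is the fiber over $F$ and $\Gamma_F$ is the group of weak automorphisms of $(E,F)$ fixing $v$.

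Here $N=n$ and the labels of $(E,F)$ are distinct, so the levels are distinct. By Lemma~\ref{lem:hom}, weak endomorphisms are triangular with scalar diagonal entries. Let $T\cong\mathbb G_m^{n-1}$ be the torus that scales the summands other than $\cO v$. Then $\Gamma_F/T$ is an affine space, so $[\widetilde Y_F/\Gamma_F]$ is even if $[\widetilde Y_F/T]$ is.

Next we stratify the chains. For a flagged bundle $G$ and $p\in\A^1$, let $G|_p^{\le w}$ be the span of the images at $p$ of all weak maps $\cL_w\to G$. By Lemma~\ref{lem:hom}, in any splitting this is the fiber of the sum of the summands of level at most $w$.

In a chain of type $(1^m)$, the bundle $G_j$ is determined by $G_{j-1}$ and the line $L_j=\ker(G_{j-1}|_0\to G_j|_0)$, which is arbitrary. Let $u_j$ be least such that $L_j\subseteq G_{j-1}|_0^{\le u_j}$.

\begin{definition}
A \emph{cell} is a nonempty set consisting of all chains with a given sequence $(u_1,\ldots,u_m)$.
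\end{definition}

\begin{lemma}\label{lem:cells}
The cells form a finite $T$-stable stratification of the variety of chains. Each cell $S$ is a $T$-equivariant tower of affine bundles over a point. The levels of $G=G_m$ are constant on $S$. The weak maps $E\to G$ form a vector bundle on $S$, and the spaces $G|_p^{\le w}$ form subbundles of $G|_p$.
\end{lemma}

\begin{proof}
On a reduced base over which the levels of $G$ are constant, the spaces of weak maps from $E$ or $\cL_w$ to $G$ have constant dimension, and evaluation at $p$ has constant rank. So the last statement follows from the earlier ones.

We prove these by induction on the length of the chain. The levels of $G_{j-1}$ have distinct labels, so the subbundles $G_{j-1}|_0^{\le w}$ form a complete flag. The lines $L_j$ with a given $u_j$ form the complement of a hyperplane bundle in the projective bundle of $G_{j-1}|_0^{\le u_j}$, and this is an affine bundle. Such a line is the image at $0$ of a weak map $\cL_{u_j}\to G_{j-1}$ whose component on the summand $\cL_{u_j}$ is a nonzero scalar. We may use the image of this map as that summand. Then $G_j$ is obtained from $G_{j-1}$ by replacing $\cL_{u_j}$ with $\cL_{u_j-n}$, so its levels are constant.
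\end{proof}

Put $V=E|_1$ and $\bar V=\bar E|_1$. Note that $G|_1=\bar V$ for every chain, and that $\iota_1$ is the projection $V\to\bar V$. For a cell $S$, let $P\to S$ be the vector bundle of maps $V\to\bar V$ that send $E|_1^{\le w}$ into $G|_1^{\le w}$ for every $w$. In bases adapted to the two flags its fibers are the space $P(r)$ from the proof of Lemma~\ref{lem:dual}. Let $P^\circ\subseteq P$ be the open set of cyclic maps.

\begin{lemma}\label{lem:strata}
If $[P^\circ/T]$ is even for every $F$ and every cell, then $\mathcal M_E$ is even.
\end{lemma}

\begin{proof}
The part of $\widetilde Y_F$ over $S$ maps to $P^\circ$ by first forgetting $A$ and then evaluating the weak map $\theta$ at $1$. By Lemma~\ref{lem:cells} and the proof of Lemma~\ref{lem:dual}, both steps are $T$-equivariant affine bundles. So each $[\widetilde Y_F/T]$ is stratified by even stacks, and the lemma follows from the discussion above.
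\end{proof}

\subsection{A regular sequence}

\begin{lemma}\label{lem:regular}
For every $F$ and every cell, $[P^\circ/T]$ is even.
\end{lemma}

\begin{proof}
We may assume $P^\circ\ne\varnothing$. Then $d_i=r_i-i$ is positive for every $i$, by Lemma~\ref{lem:row}. Let $R=H_T^*(\mathrm{pt})$, a polynomial ring in $n-1$ variables. Since $P^\circ$ is smooth and irreducible, by Poincar\'e duality it suffices to show that $H_T^*(P^\circ)$ is a finite-dimensional quotient of $R$.

We impose cyclicity one row at a time. The flag $G|_1^{\le w}$ gives a quotient bundle $\bar V_i$ of $\bar V$ of each rank $0\le i\le n-1$ on $S$. Let $P_i$ be the image of $P$ in $\Hom(V,\bar V_i)$, and let $U_i\subseteq P_i$ be the open set of cyclic maps. Thus $U_0=S$ and $U_{n-1}=P^\circ$. Put $M_i=H_T^*(U_i)$. By Lemma~\ref{lem:cells}, $M_0=R$ and $H_T^*(P_i)=R$.

Let $Q_i\subseteq P_i$ be the preimage of $U_{i-1}$. It is an affine bundle of rank $r_i$ over $U_{i-1}$. Put $Z_i=Q_i\setminus U_i$, and let $\widetilde Z_i\subseteq Q_i\times\A^1$ be the locus where $x\iota_1-\theta$ does not map onto $\bar V_i$. As in Lemma~\ref{lem:row}, $\widetilde Z_i$ is an affine bundle of rank $i-1$ over $U_{i-1}\times\A^1$, and the projection $\pi:\widetilde Z_i\to Q_i$ is finite with image $Z_i$. In particular $\widetilde Z_i$ is smooth of dimension $\dim Q_i-d_i$.

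By the same lemma, $\widetilde Z_i\to Z_i$ induces an isomorphism on $H_c^*$ of every geometric fiber over $U_{i-1}$. By proper base change it therefore induces an isomorphism $H_c^*([Z_i/T])\cong H_c^*([\widetilde Z_i/T])$. Substitute this into the long exact sequence of $Z_i\subset Q_i$ and apply Poincar\'e duality. We get the exact sequence
\[
 \cdots\to H_T^{k-2d_i}(\widetilde Z_i)\xrightarrow{\ \pi_*\ }H_T^k(Q_i)\to H_T^k(U_i)\to H_T^{k+1-2d_i}(\widetilde Z_i)\to\cdots.
\]
Pullback identifies both $H_T^*(\widetilde Z_i)$ and $H_T^*(Q_i)$ with $M_{i-1}$. By the projection formula, $\pi_*$ is then multiplication by the class of the cycle $\pi_*[\widetilde Z_i]$. The closure of this cycle in $P_i$ has a class $\varepsilon_i\in R$ of degree $2d_i$ that restricts to it. Ignoring shifts of degree, we obtain an exact sequence of $R$-modules
\begin{equation}\label{eq:gysin}
 0\to M_{i-1}/\varepsilon_iM_{i-1}\to M_i\to\ker(\varepsilon_i:M_{i-1}\to M_{i-1})\to0.
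\end{equation}

It follows by induction that $M_i$ is finitely generated and that
\[
 \Supp M_i=\Supp M_{i-1}\cap\{\varepsilon_i=0\}=\{\varepsilon_1=\cdots=\varepsilon_i=0\}.
\]

On the other hand, $T$ acts on $P^\circ$ with trivial stabilizers. Indeed, suppose $\tau\in T$ commutes with a cyclic map $\theta:V\to\bar V$, and let $W\subseteq V$ be its fixed space. Then $W$ contains $v(1)$. Since $\tau$ is semisimple, its fixed space in $\bar V$ is $\iota_1W$, so $\theta W\subseteq\iota_1W$. By \eqref{eq:generate}, $W=V$ and $\tau=1$.

Consequently $M_{n-1}$ is finite-dimensional, and $\varepsilon_1,\ldots,\varepsilon_{n-1}$ have no common zero other than the origin. They are $n-1$ homogeneous polynomials of positive degree in $n-1$ variables, so they form a regular sequence. A second induction now shows that the kernel in \eqref{eq:gysin} vanishes and that $M_i=R/(\varepsilon_1,\ldots,\varepsilon_i)$ for every $i$.
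\end{proof}

\begin{corollary}\label{cor:even}
For every pointed bundle $(E,v)$, the stack $\mathcal M_E$ is even.
\end{corollary}

\begin{proof}
Combine Lemmas~\ref{lem:strata} and~\ref{lem:regular}.
\end{proof}

\section{Positivity}

\paragraph{The Springer action.}
Write $V_\lambda$ for the irreducible representation of $S_k$ indexed by $\lambda\vdash k$, with $V_{(k)}$ trivial. For a composition $\alpha$ of $k$, let $\pi_\alpha$ be the proper map to $[\mathfrak{gl}_k/GL_k]$ whose fiber over $A$ is the variety of $A$-stable flags of type $\alpha$. Springer theory~\cite{Lusztig81,BM83} gives an action of $S_k$ on $R\pi_{(1^k)*}\Ql$, commuting with Frobenius, whose invariants under the Young subgroup $S_\alpha$ are $R\pi_{\alpha*}\Ql$. Write
\[
 R\pi_{(1^k)*}\Ql=\bigoplus_{\lambda\vdash k}V_\lambda\otimes\cS_\lambda.
\]
By Young's rule and the trace formula, the trace of Frobenius on the stalk of $\cS_\lambda$ at $A$ is $\langle\Fl(A),s_\lambda\rangle$.

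The endomorphisms $A$ and $z_G$ define a map
\[
 [Y_E/\Gamma_E]\longrightarrow[\mathfrak{gl}_n/GL_n]\times[\mathfrak{gl}_m/GL_m],
\]
and $\mathcal M_E$ is the pullback of $\pi_{(1^n)}\times\pi_{(1^m)}$ along it. Let $\cS_{\lambda\nu}$ be the pullback of $\cS_\lambda\boxtimes\cS_\nu$. By proper base change, $S_n\times S_m$ acts on $H_c^*(\mathcal M_E)$, and
\begin{equation}\label{eq:isotypic}
 H_c^*(\mathcal M_E)=\bigoplus_{\lambda\vdash n,\ \nu\vdash m}V_\lambda\otimes V_\nu\otimes H_c^*\bigl([Y_E/\Gamma_E],\cS_{\lambda\nu}\bigr).
\end{equation}
Let $N_{\lambda\nu}(E,i)$ be the multiplicity of $V_\lambda\otimes V_\nu$ in $H_c^{2i}(\mathcal M_E)$.

\begin{theorem}\label{thm:main}
For all $\lambda\vdash n$ and $\nu\vdash m$, summing over isomorphism classes of pointed bundles,
\[
 \langle\omega\Delta'_{s_\nu}e_n,s_\lambda\rangle
 =\sum_{(E,v)}\sum_iN_{\lambda\nu}(E,i)\,q^{\,i+\area(E)-(n-1)m-n}\,t^{\area(E)},
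\]
and this lies in $\N[q,t]$. In particular, $\Delta'_{s_\nu}e_n$ is Schur positive.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:even} and \eqref{eq:isotypic}, $H_c^*([Y_E/\Gamma_E],\cS_{\lambda\nu})$ vanishes in odd degrees. In degree $2i$ it has dimension $N_{\lambda\nu}(E,i)$, and all its Frobenius eigenvalues equal $q_0^i$. Since $\Gamma_E$ is connected, the trace formula gives, for every power $q$ of $q_0$,
\[
 \frac1{\#\Gamma_E(\F_q)}\sum_{(G,\theta,A)\in Y_E(\F_q)}
 \langle\Fl(A),s_\lambda\rangle\langle\Fl(z_G),s_\nu\rangle
 =\sum_iN_{\lambda\nu}(E,i)\,q^i.
\]
By Theorem~\ref{thm:formula}, the stated sum is finite and the stated identity holds for all large powers $q$ of $q_0$. Both sides are rational functions of $q$ and $t$, so it holds identically.

Thus the left side lies in $\N[q^{\pm1},t]$. It is symmetric in $q$ and $t$, because exchanging them takes $\Ht_\mu$ and $B_\mu$ to $\Ht_{\mu'}$ and $B_{\mu'}$. Hence it contains no negative power of $q$.
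\end{proof}

\begin{corollary}\label{cor:main}
For every $n$ and every partition $\nu$, the function $\Delta_{s_\nu}e_n$ is Schur positive.
\end{corollary}

\begin{proof}
By the branching rule, $s_\nu[B_\mu]=\sum_\kappa s_\kappa[B_\mu-1]$, where $\kappa$ runs over the partitions for which $\nu/\kappa$ is a horizontal strip. So $\Delta_{s_\nu}=\sum_\kappa\Delta'_{s_\kappa}$, and Theorem~\ref{thm:main} applies to each term.
\end{proof}

\begin{remark}
Since $\Delta'_f\Delta'_g=\Delta'_{fg}$, the Littlewood--Richardson rule shows that any product of operators $\Delta_{s_\nu}$, $\Delta'_{s_\nu}$, and $\nabla$ sends $e_n$ to a Schur positive function. The proof also gives positivity separately for each splitting type $0=a_1\le\cdots\le a_n$ of $E$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} describes the Schur coefficients as multiplicities, and we do not have a tableau rule for them. Nor does our argument address the vanishing of sheaf cohomology on the Hilbert scheme, which is how the case $\Delta_{s_\nu}\nabla e_n$ was proved in~\cite{Haiman02}.
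\end{remark}

\end{document}
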